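\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\nh}{\nabla_H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cY}{\mathcal Y}
\allowdisplaybreaks

\begin{document}

\title[Primitive equations with half a vertical derivative]{The Sharp Regularity Threshold for the 3D Primitive Equations with Only Horizontal Viscosity and Diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 3D primitive equations without vertical viscosity and vertical diffusion. Global weak solutions are shown to exist for all initial data in $L^2_xL^\infty_z$. They are unique if the data also have half a vertical derivative in $L^2$. In particular, the system is globally well-posed for large data with $s>\frac12$ vertical derivatives and no horizontal ones, which includes all $H^1$ data. The exponent $\frac12$ is optimal: in the non-rotating case, for every $s<\frac12$, there are arbitrarily small $C^s$ data which generate a continuum of solutions, without any external force.
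\end{abstract}

\maketitle

\section{Introduction}

Large-scale motions of the ocean and the atmosphere are modelled by the primitive equations, in which hydrostatic balance replaces the vertical momentum equation. Turbulent mixing acts mainly in the horizontal directions, and keeping only this part of the dissipation leads to
\begin{gather*}
\partial_tv+v\cdot\nh v+w\partial_zv-\Delta_Hv+f_0v^\perp+\nh p=0,\\
\partial_zp+T=0,\qquad \nh\cdot v+\partial_zw=0,\\
\partial_tT+v\cdot\nh T+w\partial_zT-\Delta_HT=0.
\end{gather*}
Here $(v,w)$ is the velocity, $v^\perp=(-v^2,v^1)$, $T$ is the temperature, $p$ the pressure and $f_0\in\mathbb R$ the Coriolis parameter. The operators $\nh$ and $\Delta_H$ act in $x=(x_1,x_2)$.

With full dissipation, global weak solutions go back to Lions, Temam and Wang \cite{LTW}, and global strong solutions with $H^1$ data to Cao and Titi \cite{CT}. Existence and uniqueness persist for data with one vertical derivative \cite{Ju} and for continuous data \cite{KPRZ}. Very recently, Liao and Tan \cite{LT} and Li, Liu, Titi and Wang \cite{LLTW3} found unbounded data for which uniqueness fails. Without any dissipation, smooth solutions can blow up \cite{CINT}.

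For the system above, Cao, Li and Titi \cite{CLT16} proved global well-posedness for $H^2$ data. In \cite{CLT17} they obtained local solutions for $H^1$ data, and global ones if moreover the data are bounded and $\partial_zv_0\in L^m$ for some $m>2$. For the velocity equation in a cylinder, Hussein, Saal and Wrona \cite{HSW} reduced the hypotheses of the global result to $v_0\in L^2$ and $\partial_zv_0\in L^m$, $m>2$. See also Fang and Han \cite{FH} for work in an anisotropic framework. To our knowledge, global existence has remained open even for general $H^1$ data.

Our goal is to determine how much regularity is really needed. We use the formulation of \cite{CLT16}, obtained from a layer of depth $h$ by subtracting a linear temperature profile and reflecting in $z$. All functions are periodic on $\Omega=M\times(-h,h)$, $M=(0,1)^2$, and $U=(v,T)$ solves
\begin{gather}
\partial_tU+v\cdot\nh U+w\partial_zU-\Delta_HU+(f_0v^\perp+\nh p_s,0)=\cL U,\label{PE}\\
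w=-\int_0^z\nh\cdot v\,dz',\qquad \cL U=\Big(\nh\int_0^zT\,dz',\ -\frac wh\Big),\qquad p_s=p_s(t,x).\nonumber
\end{gather}
We call $U\in L^2(\Omega)$ \emph{admissible} if $v$ is even in $z$, $T$ is odd in $z$ and $\nh\cdot\bar v=0$, where the bar is the vertical mean.

The norms of $L^q(\Omega)$ and $L^q(M)$ are written $\|\cdot\|_q$ and $\|\cdot\|_{q,M}$. We set
$$
f^\sharp(x)=\operatorname*{ess\,sup}_z|f(x,z)|,\qquad \|f\|_X=\|f^\sharp\|_{2,M},\qquad H^{0,s}=L^2(M;H^s_{\rm per}(-h,h)).
$$
Thus $X=L^2_xL^\infty_z$, and $H^s(\Omega)\subset H^{0,s}\subset X$ when $s>\frac12$.

\begin{definition}
A global weak solution with datum $U_0$ is a weakly continuous map $U:[0,\infty)\to L^2(\Omega)$ with admissible values and $U(0)=U_0$, such that

(i) $\nh U\in L^2(\Omega\times(0,\cT))$ and $U^\sharp\in L^4(M\times(0,\cT))$ for all $\cT<\infty$;

(ii) \eqref{PE} holds in distributions, with the advection written as $\nh\cdot(v\otimes U)+\partial_z(wU)$.
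\end{definition}

Our first result requires no smallness and no horizontal derivative.

\begin{theorem}\label{thm1}
Let $f_0\in\mathbb R$, and let $U_0\in X$ be admissible.

(i) There is a global weak solution with datum $U_0$.

(ii) Every such solution lies in $C([0,\infty);L^2)$. If $U_0\in H^{0,s}$, $0<s\le1$, then
$$
U\in L^\infty(0,\cT;H^{0,s}),\qquad \nh U\in L^2(0,\cT;H^{0,s})\qquad\text{for all }\cT<\infty,
$$
and $U\in C([0,\infty);H^{0,s})$ if $s<1$.

(iii) If $U_0\in H^{0,1/2}$, the weak solution is unique. For $\frac12\le s<1$, the map $U_0\mapsto U$ is continuous from $X\cap H^{0,s}$ to $C([0,\cT];H^{0,s})$.
\end{theorem}

The second result shows that the exponent $\frac12$ cannot be lowered, even for H\"older continuous data and solutions.

\begin{theorem}\label{thm2}
Let $f_0=0$, $0<s<\frac12$ and $\varepsilon>0$. There is an admissible datum $U_0=(v_0,0)$, with $\|v_0\|_{C^s}<\varepsilon$, which generates a continuum of distinct global weak solutions. All of them belong to $C([0,\infty);C^s)\cap L^\infty_{\rm loc}((0,\infty);H^2)$.
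\end{theorem}

Since $C^{s'}\subset H^s$ for $s<s'$, uniqueness fails in $L^\infty\cap H^s$ for every $s<\frac12$. We do not prove Theorem \ref{thm2} for $f_0\ne0$, and we do not treat data in $H^{0,1/2}\setminus X$.

The main point in the proof of Theorem \ref{thm1} is that $m=U^\sharp$ satisfies the two-dimensional inequality
\begin{equation}\label{HJ}
\partial_tm-\Delta_Hm\le m|\nh m|+g,
\end{equation}
because $w\partial_zU$ contributes nothing at a vertical maximum. As in \cite{CT,CLT16}, the two-dimensionality of $p_s$ gives an $L^2$ bound on $g$. We show that this prevents blow-up in \eqref{HJ}, by using an exponent that grows in time, as in Gross's work on hypercontractivity \cite{Gr}. No derivative of the data enters, in contrast with the logarithmic Sobolev inequalities of \cite{CLT16,CLT17}. Vertical regularity is then propagated by doubling the variable $z$, in the spirit of \cite{BJ}. For uniqueness we estimate differences in $H^{0,-1/2}$ and use a doubly logarithmic Osgood inequality. These two devices are due to Iftimie \cite{If} and Paicu \cite{Pa}, for the anisotropic Navier--Stokes equations; see also \cite{LLTW2} for the fully viscous 2D primitive equations.

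Theorem \ref{thm2} follows the route from instability to non-uniqueness of \cite{JS,ABC}. The unstable solution consists of oscillating shear layers of alternating direction which accumulate at $z=0$. A vertical velocity bends a layer, this changes the stress in the layer, and a larger vertical velocity is passed to the next one. For the fully viscous equations, alternating layers are used in \cite{LT}, and this feedback mechanism in \cite{LLTW3}. Here the vertical frequencies can be arbitrarily high, which makes the datum H\"older continuous. The price is that we need an arbitrarily large amplification factor, and we obtain it by complex analysis.

Theorem \ref{thm1} settles in particular the $H^1$ problem left open in \cite{CLT17}.

\begin{corollary}\label{cor}
Every admissible $U_0\in H^{0,s}$, $s>\frac12$, generates a unique global weak solution. If $U_0\in H^1(\Omega)$, it is a global strong solution: for all $\cT<\infty$,
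$$
U\in L^\infty(0,\cT;H^1),\qquad\nh U\in L^2(0,\cT;H^1),\qquad\partial_tU\in L^2(0,\cT;L^2).
$$
\end{corollary}

Section \ref{sec2} contains the tools. We bound $U^\sharp$ in section \ref{sec3}, derive the vertical estimates in section \ref{sec4}, and prove Theorem \ref{thm1} and Corollary \ref{cor} in section \ref{sec5}. Theorem \ref{thm2} is proved in section \ref{sec6}, up to an amplification lemma whose proof forms the appendix. Constants $C$ may change at each occurrence.

\section{Preliminaries}\label{sec2}

We begin with three inequalities on $M$. They will often be applied to a vertical norm of a function on $\Omega$.

\begin{lemma}
For $4\le q<\infty$ and $\epsilon>0$, with constants independent of $q$,
\begin{gather}
\|\phi\|_{q,M}\le C\sqrt q\,\|\phi\|_{2,M}^{2/q}\|\phi\|_{H^1(M)}^{1-2/q},\label{GN}\\
\log\int_Me^\phi dx\le C\big(1+\|\phi\|_{H^1(M)}^2\big),\label{Tr}
\end{gather}
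and, whenever $\alpha\ge0$ and $|\nh\alpha|\le\beta$,
\begin{equation}\label{tri}
\int_M|\phi|\alpha\beta\,dx\le\epsilon\|\beta\|_{2,M}^2+C_\epsilon\Big(1+\|\phi\|_{q,M}^{\frac{2q}{q-2}}\Big)\|\alpha\|_{2,M}^2.
\end{equation}
\end{lemma}

\begin{proof}
The first two are the classical Gagliardo--Nirenberg and Trudinger inequalities. Interpolating between $L^2$ and $L^4$ gives
$\|\alpha\|_{\frac{2q}{q-2},M}\le C\|\alpha\|_{2,M}^{1-2/q}(\|\alpha\|_{2,M}+\|\beta\|_{2,M})^{2/q}$.
Then \eqref{tri} follows from the H\"older and Young inequalities.
\end{proof}

The next lemma is the source of our global bounds.

\begin{lemma}\label{key}
Let $m\ge0$ be bounded, belong to $H^1(M\times(0,\cT))$, and satisfy \eqref{HJ} in distributions, with $g\ge0$. Then $\sup_{t\le\cT}\|m\|_{4,M}$ is bounded in terms of $\cT$, $\|m(0)\|_{H^1(M)}$ and $\int_0^\cT\|g\|_{2,M}^2dt$ only.
\end{lemma}

\begin{proof}
For a constant $\Gamma\ge1$, put
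$$
q(t)=\Gamma e^{\Gamma t},\qquad L(t)=\log\int_Me^{qm}dx\ge0,\qquad\varphi=e^{(qm-L)/2}.
$$
Then $\|\varphi\|_{2,M}=1$ and $2\nh\varphi=q\varphi\nh m$. Testing \eqref{HJ} with $q\varphi^2$ gives
$$
L'+4\|\nh\varphi\|_{2,M}^2\le\int_M\big(\Gamma qm\varphi^2+2m\varphi|\nh\varphi|+qg\varphi^2\big)dx.
$$
From $qm\le L+2\log_+\varphi$ we get $qm\le L+2\varphi$ and $m^2\le2L^2/q^2+8\varphi$. Also $\int_M\varphi^3dx\le\|\varphi\|_{4,M}^2\le C\|\varphi\|_{H^1(M)}$. Hence
$$
L'+3\|\nh\varphi\|_{2,M}^2\le\Gamma L+2L^2/q^2+C(\Gamma+q\|g\|_{2,M})\|\varphi\|_{H^1(M)}.
$$
By the Young inequality, $Y=L/q^2$ satisfies
$$
Y'\le-\Gamma Y+2Y^2+C\big(e^{-2\Gamma t}+\|g\|_{2,M}^2\big).
$$
By \eqref{Tr}, $Y(0)\le C(1+\|m(0)\|_{H^1(M)}^2)$. So, as long as $Y\le\Gamma/2$,
$$
Y\le Y_*:=C\Big(1+\|m(0)\|_{H^1(M)}^2+\int_0^\cT\|g\|_{2,M}^2dt\Big),
$$
with $C\ge1$ independent of $\Gamma$. Choose $\Gamma=4Y_*$. Then $Y\le Y_*$ on $[0,\cT]$ by continuity, and we conclude with $m^4\le24e^{qm}$.
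\end{proof}

Let $K\in C^1(\mathbb R\setminus\{0\})$ be even, with $0\le K(\sigma)\le C\sigma^{-2}$ and $|\sigma K'(\sigma)|\le4K(\sigma)$. For periodic functions of $z$, write $\delta f=f(z)-f(z')$ and
$$
\cE_K(f,g)=\int_{-h}^h\int_{\mathbb R}K(z-z')\,\delta f\cdot\delta g\,dz'dz,\qquad\cE_K(f)=\cE_K(f,f).
$$

\begin{lemma}\label{comm}
For periodic $f,g\in H^{3/2}$ and periodic Lipschitz $\Psi$,
$$
|\cE_K(\Psi f',g)+\cE_K(f,\Psi g')|\le6\|\Psi'\|_{L^\infty}\cE_K(f)^{1/2}\cE_K(g)^{1/2}.
$$
\end{lemma}

\begin{proof}
By density we may take $f,g$ smooth. The sum equals
$$
\iint K\,\big(\Psi(z)\partial_z+\Psi(z')\partial_{z'}\big)(\delta f\cdot\delta g)
=-\iint\big[K'\delta\Psi+K(\Psi'(z)+\Psi'(z'))\big]\delta f\cdot\delta g.
$$
The diagonal gives no boundary term, since $K\,\delta\Psi\,\delta f\cdot\delta g=O(|z-z'|)$. The bracket is at most $6\|\Psi'\|_{L^\infty}K$ in modulus.
\end{proof}

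Our approximate solutions are supplied by \cite[Theorem 1.1]{CLT16}.

\begin{proposition}[Cao, Li and Titi]\label{CLT}
For admissible $U_0\in H^2(\Omega)$, system \eqref{PE} has a unique global solution such that, for all $\cT<\infty$,
\begin{equation}\label{H2}
\begin{gathered}
U\in L^\infty(0,\cT;H^2)\cap C([0,\cT];H^1),\\
\nh U\in L^2(0,\cT;H^2),\qquad\partial_tU\in L^2(0,\cT;H^1).
\end{gathered}
\end{equation}
\end{proposition}

\section{Low order estimates}\label{sec3}

In this section $U$ is a solution from Proposition \ref{CLT}, $m=U^\sharp$ and $D=\|U\|_2+\|\nh U\|_2$. Since $\|(\cL U)^\sharp\|_{2,M}\le CD$, testing \eqref{PE} with $U$ yields
\begin{equation}\label{en}
\sup_{t\le\cT}\|U\|_2^2+\int_0^\cT D^2dt\le C_\cT\|U_0\|_2^2.
\end{equation}
Let $\mathbb Q=\nh\Delta_H^{-1}\nh\cdot$, which is bounded on $L^q(M)$ for $1<q<\infty$. The vertical mean of \eqref{PE} gives
\begin{equation}\label{ps}
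\nh p_s=-\mathbb Q\Big(\nh\cdot\overline{v\otimes v}+f_0\bar v^\perp-\nh\overline{\textstyle\int_0^zT\,dz'}\Big).
\end{equation}
Therefore $g:=|\nh p_s|+(\cL U)^\sharp$ obeys
\begin{equation}\label{g}
\|g\|_{4/3,M}\le C(1+\|m\|_{4,M})D,\qquad\|g\|_{2,M}\le C\big(\big\||v||\nh v|\big\|_2+D\big).
\end{equation}

\begin{proposition}\label{max}
The function $m$ is bounded, belongs to $H^1(M\times(0,\cT))$, and satisfies \eqref{HJ}.
\end{proposition}

\begin{proof}
By \eqref{H2}, $U$ is bounded, and $U,\partial_tU,\nh U,\nh^2U$ are square integrable in $(t,x)$ with values in $H^1_z\subset C_z^0$. This gives the first two claims. Write $m=\max\{e\cdot U(t,x,z):z\in[-h,h],\,|e|=1\}$ and choose a measurable maximizer $(z_*,e_*)(t,x)$. For any increment $(t',x')$,
$$
m(t+t',x+x')-m(t,x)\ge e_*\cdot\big(U(t+t',x+x',z_*)-U(t,x,z_*)\big).
$$
The first difference quotients of $U$, and the second ones in $x$, converge locally in $L^2_{t,x}C^0_z$. Using increments of both signs, we obtain
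$$
\partial_tm=e_*\cdot\partial_tU(z_*),\qquad\nh m=e_*\cdot\nh U(z_*),\qquad\Delta_Hm\ge e_*\cdot\Delta_HU(z_*),
$$
the last in distributions. For a.e.\ $(t,x)$, every term of \eqref{PE} is continuous in $z$, and $e_*\cdot\partial_zU(z_*)=0$. Moreover $U(z_*)=me_*$, so $e_*\cdot(v^\perp(z_*),0)=0$. Evaluating \eqref{PE} at $z_*$ and multiplying by $e_*$ gives \eqref{HJ}.
\end{proof}

\begin{proposition}\label{bound}
Let $\mathcal K$ be a set of admissible $H^2$ data such that the functions $(U_0^\sharp)^2$, $U_0\in\mathcal K$, are uniformly integrable on $M$. Then the corresponding solutions satisfy
$$
\int_0^\cT\|U^\sharp\|_{4,M}^4dt\le C(\mathcal K,\cT).
$$
\end{proposition}

\begin{proof}
\textbf{Step 1: short times.} For $\kappa\ge1$ let $\mu=(m-\kappa)_+$, $y=\|\mu\|_{2,M}^2$ and $Z=\|\mu\|_{H^1(M)}$. Test \eqref{HJ} with $\mu$. Using $m\le\mu+\kappa$, \eqref{g} and $\|\mu\|_{4,M}^2\le C\sqrt yZ$, we find
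$$
\tfrac12y'+Z^2\le y+C\sqrt yZ^2+\kappa\sqrt yZ+CD(\sqrt yZ+\kappa^2).
$$
While $y$ stays below a small constant $c_0$, it follows that $y'+Z^2\le C(\kappa^2+D^2)y+C\kappa^2D$. For $t\le\kappa^{-2}$, the Gronwall inequality and \eqref{en} then give
$$
y(t)+\int_0^tZ^2dt'\le C_1\big(y(0)+\kappa^2\sqrt t\big),
$$
with $C_1=C_1(\mathcal K)$ independent of $\kappa$. By uniform integrability we can fix $\kappa$, and then $\tau\le\kappa^{-2}$, so that the right side is at most $c_0/2$ on $[0,\tau]$ for all $U_0\in\mathcal K$. Hence $\int_0^\tau\|m\|_{4,M}^4dt\le C$, and $\|m(t_1)\|_{H^1(M)}\le C$ for some $t_1\in(0,\tau)$.

\textbf{Step 2: later times.} Let $Y=\|v\|_4^2$ and $B=\||v||\nh v|\|_2$, and note that $Y(t_1)\le C$. Test the equation for $v$ with $|v|^2v$. By \eqref{GN}, \eqref{en} and \eqref{g},
\begin{align*}
\tfrac14(Y^2)'+B^2&\le\|g\|_{2,M}\|v\|_{L^4_xL^2_z}\big\||v|^2\big\|_{L^4_xL^2_z}\\
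&\le C(B+D)D^{1/2}Y^{1/2}(Y+B)^{1/2}\le\tfrac12B^2+C(1+D^2)(1+Y^2).
\end{align*}
Thus $\int_{t_1}^\cT B^2dt\le C$, and so $\int_{t_1}^\cT\|g\|_{2,M}^2dt\le C$. Lemma \ref{key}, applied from time $t_1$, finishes the proof.
\end{proof}

\section{Vertical energy inequalities}\label{sec4}

We now consider arbitrary weak solutions. Formula \eqref{ps} remains valid and gives $\nh p_s\in L^2_tH^{-1}_x$. Hence each vertical Fourier coefficient $\hat U(\zeta)$, $\zeta\in\frac\pi h\mathbb Z$, lies in $L^2_tH^1_x\cap L^4_{t,x}$ and has its time derivative in the dual space $L^2_tH_x^{-1}+L^{4/3}_{t,x}$. It is therefore continuous in $L^2(M)$ and satisfies the usual energy identity. The same holds, with values in $L^2_z$, for vertical mollifications of $U$.

For $0<r\le1$ let $K_r(\sigma)=r^3(r^2+\sigma^2)^{-2}$. By Parseval's identity,
\begin{equation}\label{semi}
[f]_r^2:=\int_M\cE_{K_r}(f)\,dx\simeq\sum_\zeta\min\{1,r^2\zeta^2\}\|\hat f(\zeta)\|_{2,M}^2.
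\end{equation}
We shall also use the representation
\begin{equation}\label{Psi}
w=-\nh\cdot\Psi,\qquad\Psi=\int_0^z(v-\bar v)\,dz',\qquad|\partial_z\Psi|\le2U^\sharp,
\end{equation}
in which $\Psi$ is periodic.

\begin{proposition}\label{vert}
Every weak solution satisfies
\begin{equation}\label{tail}
\sup_{t\le\cT}[U]_r^2+\int_0^\cT[\nh U]_r^2dt\le C\big([U_0]_r^2+r^2\big),\qquad0<r\le1,
\end{equation}
where $C$ depends only on $h$, $\cT$ and $\int_0^\cT(\|U^\sharp\|_{4,M}^4+\|\nh U\|_2^2)dt$.
\end{proposition}

\begin{proof}
Let $U^\epsilon=\rho_\epsilon*U$ be a mollification in $z$. Then
$$
\partial_tU^\epsilon-\Delta_HU^\epsilon+w\partial_zU^\epsilon+(f_0(v^\epsilon)^\perp+\nh p_s,0)=(\cL U-v\cdot\nh U)^\epsilon+R^\epsilon,
$$
where $R^\epsilon=\int\rho_\epsilon'(z-z')\,\delta w\,U(z')\,dz'+(U\partial_zw)^\epsilon$ is the commutator of \cite{DL}. For fixed $(t,x)$ we have $\|R^\epsilon\|_{L^2_z}\le CU^\sharp\|\partial_zw\|_{L^2_z}$. Also $R^\epsilon\to0$ in $L^2_z$ when $w$ is smooth, and hence for $w\in H^1_z$ by density. By dominated convergence, $R^\epsilon\to0$ in $L^{4/3}_{t,x}L^2_z$.

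Write $\cE=\cE_{K_r}$, a bounded form on $L^2_z$, and apply $\int_M\cE(\cdot,U^\epsilon)dx$ to the equation. The Coriolis and pressure terms vanish. By \eqref{Psi} and an integration by parts in $x$,
$$
\int_M\cE(w\partial_zU^\epsilon,U^\epsilon)\,dx=\sum_{i=1}^2\int_M\big[\cE(\Psi_i\partial_z\partial_iU^\epsilon,U^\epsilon)+\cE(\partial_iU^\epsilon,\Psi_i\partial_zU^\epsilon)\big]dx.
$$
Put $\alpha=\cE(U)^{1/2}$ and $\beta=\cE(\nh U)^{1/2}$. Mollification decreases $\cE$, so Lemma \ref{comm} bounds this term by $C\int_MU^\sharp\alpha\beta\,dx$.

Now let $\epsilon\to0$. We have $\delta(v\cdot\nh U)=v(z)\cdot\nh\delta U+\delta v\cdot\nh U(z')$. Multiply by $\delta U$, and in the second term move the derivative off $U(z')$. This bounds the horizontal advection by $C\int_MU^\sharp\alpha\beta\,dx$ as well. Finally, $[\cL U]_r\le Cr\|\partial_z\cL U\|_2\le Cr\|\nh U\|_2$. By \eqref{tri} with $q=4$,
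$$
[U(t)]_r^2+\int_0^t[\nh U]_r^2\le[U_0]_r^2+C\int_0^t\Big(\big(1+\|U^\sharp\|_{4,M}^4\big)[U]_r^2+r^2\|\nh U\|_2^2\Big),
$$
and the Gronwall inequality gives \eqref{tail}.
\end{proof}

Next let $\Lambda=1+2\pi|\partial_z|$ and $|f|_\sigma=\|\Lambda^\sigma f\|_{L^2_z}$. With $K(\sigma)=\sigma^{-2}$ one has $\int\Lambda f\cdot g\,dz=\int f\cdot g\,dz+\cE_K(f,g)$. This identity, and a splitting of frequencies at $e^{2N}$, $N\ge1$, give respectively
\begin{equation}\label{prod}
|fg|_{1/2}\le C\big(f^\sharp|g|_{1/2}+|f|_{1/2}\,g^\sharp\big),\qquad g^\sharp\le C\big(\sqrt N|g|_{1/2}+e^{-N}|g|_1\big).
\end{equation}

\begin{proposition}\label{diff}
Let $U_1,U_2$ be weak solutions with $U_i\in L^\infty(0,\cT;H^{0,1/2})$ and $\nh U_i\in L^2(0,\cT;H^{0,1/2})$. Then $y=\|\Lambda^{-1/2}(U_1-U_2)\|_2^2$ is absolutely continuous, and for a.e.\ $t$,
\begin{equation}\label{osg}
y'\le k(t)\big(yN\log N+e^{-N}\big)\qquad\text{for all }N\ge e^4.
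\end{equation}
Here $\int_0^\cT k\,dt$ is bounded in terms of $\cT$, these norms and $\|U_i^\sharp\|_{L^4_{t,x}}$.
\end{proposition}

\begin{proof}
Let $\tilde U=(\tilde v,\tilde T)=U_1-U_2$, $\tilde w=w_1-w_2$ and $\Phi=\Lambda^{-1}\tilde U$. Introduce the following functions of $(t,x)$:
\begin{gather*}
\alpha=|\tilde U|_{-1/2},\qquad\beta=|\nh\tilde U|_{-1/2},\qquad m=1+U_1^\sharp+U_2^\sharp,\\
a=|U_1|_{1/2}+|U_2|_{1/2},\qquad b=|\nh\tilde U|_0.
\end{gather*}
Since $\partial_z\Phi\in L^4_{t,x}L^2_z$, we may test the equation for $\tilde U$ with $\Phi$. The Coriolis and pressure terms vanish, and
\begin{align*}
\tfrac12y'+\|\beta\|_{2,M}^2={}&\int_\Omega\big[(v_1\otimes\tilde U+\tilde v\otimes U_2):\nh\Phi+\tilde wU_2\cdot\partial_z\Phi\big]\\
&+\int_\Omega w_1\Lambda\Phi\cdot\partial_z\Phi+\int_\Omega\cL\tilde U\cdot\Phi=:I_1+I_2+I_3.
\end{align*}
Clearly $|I_3|\le C\int_M\alpha\beta$. By \eqref{Psi} for $v_1$ and Lemma \ref{comm},
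$$
|I_2|=\Big|\sum_i\int_\Omega\Psi_i\big(\Lambda\partial_i\Phi\cdot\partial_z\Phi+\Lambda\Phi\cdot\partial_z\partial_i\Phi\big)\Big|\le C\int_Mm\alpha\beta.
$$
Each term of $I_1$ pairs a factor whose $|\cdot|_{-1/2}$ norm is at most $C\alpha$ with the product of a component of $U_i$ and a function $g\in\{\nh\Phi,\tilde w\}$. Since $|g|_{1/2}\le C\beta$ and $|g|_1\le Cb$, \eqref{prod} gives
$$
|I_1|\le C\int_M\big(m\alpha\beta+\sqrt Na\alpha\beta+e^{-N}a\alpha b\big).
$$
Now $a\in L^\infty_tL^2_x\cap L^2_tH^1_x\subset L^4_{t,x}$ and $\alpha\le a$, so $a\alpha b\in L^1_{t,x}$. We apply \eqref{tri} with $q=4$ to $m\alpha\beta$, and with $q=\log N$ to $\sqrt Na\alpha\beta$. For the latter, \eqref{GN} yields
$$
\|\sqrt Na\|_{q,M}^{\frac{2q}{q-2}}\le C(Nq)^{\frac q{q-2}}\|a\|_{H^1(M)}^2\le CN\log N\,\|a\|_{H^1(M)}^2.
$$
This proves \eqref{osg}.
\end{proof}

\section{Global well-posedness}\label{sec5}

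\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
(i) Let $U_0^n$ be mollifications of $U_0$ by nonnegative kernels which are even in $z$. They are admissible, $[U_0^n]_r\le[U_0]_r$, and $(U_0^n)^\sharp$ is bounded by a mollification of $U_0^\sharp$. Hence the solutions $U^n$ of Proposition \ref{CLT} satisfy \eqref{en}, Proposition \ref{bound} and \eqref{tail} uniformly in $n$.

Since $[U_0]_r\to0$ as $r\to0$, the high vertical frequencies of $U^n$ are uniformly small in $L^2(\Omega\times(0,\cT))$. So are the high horizontal ones, by \eqref{en}. Each Fourier coefficient is equicontinuous in time, by \eqref{PE}, \eqref{en} and \eqref{ps}. Thus a subsequence converges to some $U$ strongly in $L^2_{\rm loc}([0,\infty);L^2)$, almost everywhere, and weakly in $L^2$ locally uniformly in time. Moreover $\nh U^n$ and $w^n$ converge weakly in $L^2$. This allows us to pass to the limit in \eqref{PE}. Finally $U^\sharp\le\liminf(U^n)^\sharp$, so $U^\sharp\in L^4$ by Fatou's lemma.

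(ii) For $s<1$, integrate \eqref{tail} against $r^{-1-2s}dr$ on $(0,1)$ and use \eqref{semi}. For $s=1$, divide it by $r^2$ and let $r\to0$. This gives the bounds. By \eqref{tail}, the vertical Fourier series of $U$ converges in $L^2$ uniformly on $[0,\cT]$, so $U$ is continuous in $L^2$. Continuity in $H^{0,s}$, $s<1$, follows in the same way from
\begin{equation}\label{tail2}
\sup_{t\le\cT}\sum_{|\zeta|\ge2/\epsilon}|\zeta|^{2s}\|\hat U(\zeta)\|_{2,M}^2\le C\int_0^\epsilon\big([U_0]_r^2+r^2\big)\frac{dr}{r^{1+2s}}.
\end{equation}

(iii) By (ii), Proposition \ref{diff} applies to any two weak solutions with data in $X\cap H^{0,1/2}$. Let $y_\epsilon=y+\epsilon$. While $y_\epsilon$ is small, we take $N=\log(1/y_\epsilon)$ in \eqref{osg} and obtain
$$
\frac d{dt}\log\log\log\frac1{y_\epsilon}\ge-2k(t).
$$
Hence $\sup_{[0,\cT]}y\to0$ as $y(0)\to0$, provided $\int k\,dt$ stays bounded. In particular the solution is unique.

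If a sequence of data converges in $X\cap H^{0,s}$, the set of all their mollifications satisfies the hypothesis of Proposition \ref{bound}. By (i) and uniqueness, all our constants are then uniform along the sequence. So the solutions converge in $C([0,\cT];H^{0,-1/2})$. The right side of \eqref{tail2} tends to zero with $\epsilon$ uniformly along the sequence, which gives convergence in $C([0,\cT];H^{0,s})$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor}}]
Only the statement about $H^1$ data needs proof. For the approximations $U^n$, set
$$
\alpha=\|\nh U^n\|_{L^2_z},\qquad\beta=\|\nh^2U^n\|_{L^2_z},\qquad\phi=1+(U^n)^\sharp+\|\partial_zU^n\|_{L^2_z}.
$$
The estimates above, with $s=1$, bound $\phi$ in $L^4_{t,x}$. Testing \eqref{PE} with $-\Delta_HU^n$ gives
$\frac12\frac d{dt}\|\alpha\|_{2,M}^2+\|\beta\|_{2,M}^2\le C\int_M\phi\alpha\beta\,dx$.
By \eqref{tri}, $\alpha$ is bounded in $L^\infty_tL^2_x\cap L^4_{t,x}$ and $\beta$ in $L^2_{t,x}$. Then $\phi\alpha$ is bounded in $L^2_{t,x}$, and the equation bounds $\partial_tU^n$ in $L^2$. These bounds pass to the limit.
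\end{proof}

\section{Non-uniqueness below half a derivative}\label{sec6}

From now on $f_0=0$ and $0<s<\frac12$. We put $p=6/(1-2s)$ and $N=5p$.

\subsection{The layered shear flow}
For $k\in\mathbb Z$ let $\lambda_k=2\pi3^k$. Let $n_k=(1,0)$ for even $k$, $n_k=(0,1)$ for odd $k$, and $e_k=n_{k+1}$. The functions
$$
a_k=e^{-\lambda_k^2t}\cos(\lambda_kn_k\cdot x),\qquad b_k=e^{-4\lambda_k^2t}\cos(2\lambda_kn_k\cdot x)
$$
solve the heat equation. Regarding them as multiplication operators, define
\begin{gather*}
\cG\phi(t)=\int_0^te^{(t-t')\Delta_H}\phi(t')\,dt',\qquad K_k=e_k\cdot\nh\cG,\\
B_k=\lambda_k^2(b_kK_ka_k-a_kK_kb_k),\qquad A_k=K_kB_k,\qquad S_k=e^{\beta A_k},
\end{gather*}
where $\beta$ is now a constant. The operator $S_k$ will carry the vertical velocity across the $k$-th layer.

For $\phi=\sum_\xi\hat\phi(t,\xi)e^{i\xi\cdot x}$, set
$\tn{\phi}_t^2=\sum_\xi\sup_{t'\le t}|\hat\phi(t',\xi)|^2$ and $\tn\phi=\tn\phi_\infty$.
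Let $\cY_0$ be the space of periodic $\phi$ with continuous coefficients and $\tn\phi<\infty$. The operator $A_k$ shifts frequencies by $\pm\lambda_kn_k$ or $\pm3\lambda_kn_k$. At frequency $\xi$, the kernel $i(\xi\cdot e_k)e^{-|\xi|^2t}$ of $K_k$ is bounded by $t^{-1/2}$ and has $L^1$ norm at most $1/|\xi|$. Since $t^{-1/2}*t^{-1/2}=\pi$, we obtain
\begin{equation}\label{A}
\tn{A_k\phi}_t\le C\lambda_k^2\int_0^te^{-\lambda_k^2t'}\|\phi(t')\|_{2,M}\,dt',\qquad\tn{\Delta_HA_k\phi}_t\le C\lambda_k^2\tn\phi_t.
\end{equation}
(For the second bound, use the first when $|\xi|\le6\lambda_k$ and the $L^1$ norms otherwise.) The following lemma is proved in the appendix.

\begin{lemma}\label{amp}
There exist $\beta\in\mathbb R$ and $\nu\ge4N+2$ such that

(i) $\|S_k\cdots S_{k+n-1}\|_{\cY_0\to\cY_0}\le C9^{(\nu+3/8)n}$ for all $k,n\ge0$;

(ii) there are nonzero real $\phi_k\in\cY_0$, $k\ge0$, with $\phi_k=S_k\phi_{k+1}$ and $\tn{\phi_k}\le C9^{-\nu k}$.
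\end{lemma}

Fix such $\beta$ and $\nu$. Let $z_k=3^{-k}h$, $I_k=[z_{k+1},z_k]$ and $\zeta_k=\lambda_k^p$. Choose a real $\chi\in C_c^\infty(h/3,h)$ with $\int\chi^2=1$, and put $\chi_k(z)=3^{k/2}\chi(3^kz)$. For $0<z<h$ and $0\le j<n\le\infty$, define
$$
V_k=\lambda_k\zeta_k^{-1/2}\chi_k(z)\big(a_k\cos\zeta_kz+\beta b_k\sin\zeta_kz\big)e_k,\qquad V^n=\sum_{j\le k<n}V_k,
$$
and extend evenly in $z$. At each height, $V^n$ is a parallel shear flow solving the heat equation. Hence $(V^n,0)$ solves \eqref{PE}, with $w=p_s=0$. We have
$\|V_k\|_{C^s}\le C\lambda_k^{3/2}\zeta_k^{s-1/2}=C\lambda_k^{-3/2}$.
Thus $V^\infty\in C([0,\infty);C^s)$, and we fix $j$ so that $\|V^\infty(0)\|_{C^s}<\varepsilon$.

We shall repeatedly use $\sum_{k\ge0}\lambda_k^{2l}e^{-\lambda_k^2t/2}\le C_lt^{-l}$ for $l>0$. Write $V=V^n$ and
$$
\mu(t,z)=\sup_x\big(|V|+\sqrt t\,|\nh V|\big),\qquad\omega(z)=\sup_{t,x}|\partial_zV|.
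$$
On $I_k$ we have $\mu\le C\lambda_k^{3/2}\zeta_k^{-1/2}e^{-\lambda_k^2t/2}$ and $\omega\le C\lambda_k^{3/2}\zeta_k^{1/2}$. So, for $t\le1$ and uniformly in $n$,
\begin{equation}\label{V}
|V|+|\nh V|\le C,\qquad\|V\|_{C^3}\le Ct^{-N/3},\qquad\int_0^h\mu\omega\,dz\le\frac Ct.
\end{equation}

\subsection{A model equation for the vertical velocity}
On a time interval $(0,\tau)$, define
$$
\|W\|_{E_c}=\sup_{0<t<\tau}\ \sup_{0\le z\le h}t^{-c}\|W\|_{2,M},\qquad\cA_nW=\beta\sum_{j\le k<n}\int_0^z\chi_k^2A_kW\,dz'.
$$
By \eqref{A}, and since $z\le C/\lambda_k$ on $I_k$, for $c>0$ we have
\begin{equation}\label{cA}
\|\cA_nW\|_{E_c}+\|\cA_n(zW)\|_{E_{c+1/2}}\le C\|W\|_{E_c}.
\end{equation}
Here and below, $C$ is independent of $n$ and $\tau$.

\begin{lemma}\label{model}
(i) Let $\tau\le\infty$ and $W=\cA_nW+R$, where $W\in E_\nu$ if $n<\infty$, and $W\in E_{\nu+1/2}$ if $n=\infty$. Then $\|W\|_{E_{\nu+1/2}}\le C\|R\|_{E_{\nu+1/2}}$.

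(ii) There is a real solution of $\phi=\cA_\infty\phi$ with $\phi\in E_\nu$, $\Delta_H\phi\in E_{\nu-1}$ and $\phi|_{z=z_k}=\phi_k$ for $k\ge j$. For no $\tau>0$ does it belong to $E_{\nu+1/2}$.
\end{lemma}

\begin{proof}
(i) Let $c=\nu+\frac12$ and $\kappa=\|R\|_{E_c}$. The function $Y=\cA_nW$ solves $\partial_zY=\beta\chi_k^2A_k(Y+R)$ on $I_k$, $j\le k<n$. By \eqref{A},
$$
\tn{A_kR}_t\le C\kappa\min\{\lambda_k^{-2c},\lambda_k^2t^{c+1}\},\qquad\tn{A_kY}_t\le C\min\{1,\lambda_k^2t\}\tn Y_t.
$$
By causality, Lemma \ref{amp}(i) also holds for $\tn\cdot_\tau$. We have $Y(z_n)=0$ if $n<\infty$, and $\tn{Y(z_l)}_\tau=O(9^{-cl})$ as $l\to\infty$ if $n=\infty$. In both cases Duhamel's formula in $z$ gives
$$
\sup_{I_k}\tn Y_\tau\le C\kappa\sum_{l\ge k}9^{(\nu+3/8)(l-k)}\lambda_l^{-2c}\le C\kappa\lambda_k^{-2c}.
$$
Fix $t$. In the layers with $\lambda_k^2t\ge1$, this gives $\tn Y_t\le C\kappa t^c$. In the remaining layers,
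$$
\sup_{I_k}\tn Y_t\le(1+C\lambda_k^2t)\tn{Y(z_{k+1})}_t+C\kappa\lambda_k^2t^{c+1},
$$
and the sum of $\lambda_k^2t$ over these layers is at most $2$. Hence $\tn Y_t\le C\kappa t^c$ for all $z$.

(ii) Put $\phi=\exp(\beta A_k\int_0^z\chi_k^2)\phi_{k+1}$ on $I_k$, $k\ge j$, and $\phi=\phi_j$ for $z\ge z_j$. Then $\tn\phi\le C\lambda_k^{-2\nu}$ on $I_k$, and $\phi=\cA_\infty\phi$. The last step of (i) gives $\tn\phi_t\le Ct^\nu$. By \eqref{A},
$$
\tn{\Delta_H\phi}_t\le C\sum_k\lambda_k^2\min\{t,\lambda_k^{-2}\}^\nu\le Ct^{\nu-1}.
$$
If $\phi\in E_{\nu+1/2}$ for some $\tau$, then this holds for $\tau=\infty$, because $\tn\phi$ is bounded. By (i), $\phi=0$, which contradicts $\phi_j\ne0$.
\end{proof}

\subsection{The linearized system}
Consider admissible solutions $u=(f,\theta)$, with $w=-\int_0^z\nh\cdot f\,dz'$, of
\begin{equation}\label{lin}
\partial_tu-\Delta_Hu+V\cdot\nh u+(f\cdot\nh V+w\partial_zV+\nh p_s,0)=\cL u+F,
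\end{equation}
where $V=V^n$ and $F=(F_H,F_3)$. The sum $(V,0)+u$ solves \eqref{PE} when
\begin{equation}\label{nl}
F=-f\cdot\nh u-w\partial_zu.
\end{equation}
The next proposition reduces \eqref{lin} to the model equation.

\begin{proposition}\label{red}
Let $c\in\{\nu,\nu+\frac12\}$, and let $\tau$ be small, independently of $n$. Let $u$ solve \eqref{lin} on $(0,\tau)$ in the class \eqref{H2}, with $u(0)=0$. If $n=\infty$, assume that $u$ vanishes near $t=0$. Suppose that $w\in E_c$ and $\int_0^h\|F\|_{2,M}dz\le\kappa t^{c-1/2}$, and set
$$
R_F=-\cG\nh\cdot\int_0^zF_H\,dz',\qquad W=\cA_nw+R_F.
$$
Then $\|R_F\|_{E_c}\le C\kappa$ and
$$
\|w\|_{E_c}+\|W-\cA_nW-R_F\|_{E_{c+1/2}}\le C(\|W\|_{E_c}+\kappa).
$$
\end{proposition}

\begin{proof}
In $L^2(M)$, the operator $\cG$ gains a factor $t$, and $\nh\cG$ gains a factor $\sqrt t$. This proves the bound on $R_F$. Let $\Gamma=\|w\|_{E_c}+\kappa$ and
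$$
\Theta=2V\cdot\nh f-\nh\int_0^z\theta\,dz'-F_H.
$$
Since $\nh\cdot V=0$, the divergence of the equation for $f$ reads
$(\partial_t-\Delta_H)\partial_zw=\nh\cdot(\Theta+\partial_z(wV))+\Delta_Hp_s$.
As $w=0$ at $z=0,h$, we get $\nh p_s=-\mathbb Q\bar\Theta$ and
\begin{equation}\label{w}
w=\cG\nh\cdot\Big(wV+\int_0^z\Theta\,dz'-\frac zh\int_0^h\Theta\,dz'\Big).
\end{equation}

Let $f_1=-\cG(w\partial_zV)$. Then $t^{-1/2}\|f_1\|_{2,M}+\|\nh f_1\|_{2,M}\le C\Gamma\omega t^{c+1/2}$, and \eqref{V} gives
\begin{equation}\label{f1}
\int_0^h\big(\mu\|\nh f_1\|_{2,M}+\|f_1\cdot\nh V\|_{2,M}\big)dz\le C\Gamma t^{c-1/2}.
\end{equation}
Put $u_2=(f-f_1,\theta)$ and $J(t)=\int_0^h\|u_2\|_{H^1(M)}dz$. By \eqref{lin}, \eqref{f1} and the formula for $p_s$, the $L^1_zL^2_x$ norm of $(\partial_t-\Delta_H)u_2$ is at most $C(\Gamma t^{c-1/2}+J)$. Thus
$J(t)\le C\Gamma t^c+C\int_0^t(t-t')^{-1/2}J(t')\,dt'$,
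and iteration gives $J\le C\Gamma t^c$.

It remains to examine the term $2V\cdot\nh f_1$ in $\Theta$. By the product rule,
\begin{align*}
2V\cdot\nh f_1={}&\big[\partial_zV\cdot\nh\cG(wV)-V\cdot\nh\cG(w\partial_zV)\big]\\
&-\partial_z\big[V\cdot\nh\cG(wV)\big]+V\cdot\nh\cG(V\partial_zw).
\end{align*}
On $I_k$ we have $V=(c_1a_k+\beta c_2b_k)e_k$, where the functions $c_1(z),c_2(z)$ satisfy $c_1c_2'-c_1'c_2=\lambda_k^2\chi_k^2$. So the first bracket equals $\beta\chi_k^2(B_kw)e_k$ exactly. The integral over $(0,z)$ of the second term is $O(\Gamma t^{c+1/2})$ in $L^2(M)$. That of the third is $O(\Gamma t^c)$, because \eqref{f1} and the bound on $J$ give
$$
\int_0^h\|V\partial_zw\|_{2,M}\,dz\le C\int_0^h\mu\|\nh f\|_{2,M}\,dz\le C\Gamma t^{c-1/2}.
$$
Therefore $\cG\nh\cdot\int_0^z\Theta\,dz'=W+O(\Gamma t^{c+1/2})$, and \eqref{w} becomes
$$
\Big\|w-W+\frac zhW|_{z=h}\Big\|_{E_{c+1/2}}\le C\Gamma.
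$$
For small $\tau$ this implies $\Gamma\le C(\|W\|_{E_c}+\kappa)$. Since $W-\cA_nW-R_F=\cA_n(w-W)$, we conclude by \eqref{cA}.
\end{proof}

All other norms are controlled by $w$, with a loss of a power of $t$ that does not depend on $\nu$.

\begin{proposition}\label{enlin}
For $0<t\le1$, solutions of \eqref{lin} in the class \eqref{H2} satisfy
\begin{align*}
\frac d{dt}\|u\|_2^2&\le C\|u\|_2^2+Ct^{-2N}\|w\|_2^2+\|F\|_2^2,\\
\frac d{dt}\|u\|_{H^2}^2+\|\nh u\|_{H^2}^2&\le C\|u\|_{H^2}^2+Ct^{-2N}\|u\|_2^2+\|F\|_{H^2}^2.
\end{align*}
If $F$ is given by \eqref{nl}, the second inequality holds without its last term, as long as $\|u\|_{H^2}$ is below a small constant.
\end{proposition}

\begin{proof}
The first inequality follows by testing with $u$. For the second, apply $\partial^\alpha$, $|\alpha|\le2$, and test with $\partial^\alpha u$. A vertical mollification, as in Proposition \ref{vert}, justifies this, since $\partial_zw\in L^2_tL^\infty$. It also shows that $\|u\|_{H^2}^2$ is absolutely continuous. Let $Z=\|u\|_{H^2}+\|\nh u\|_{H^2}$. By interpolation in Fourier variables,
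$$
Z_1:=\|u\|_{H^1}+\|\nh u\|_{H^1}\le C\|u\|_2^{1/3}Z^{2/3}.
$$
The terms $V\cdot\nh\partial^\alpha u$, $\partial^\alpha f\cdot\nh V$ and $\partial^\alpha\cL u$ contribute at most $C\|u\|_{H^2}Z$. All other terms containing $V$ contribute at most $Ct^{-N/3}Z_1Z$, by \eqref{V}. For $\partial^\alpha w\,\partial_zV\cdot\partial^\alpha f$ this holds because $\|\partial^\alpha w\|_2\le CZ_1$ if $\alpha$ is purely vertical, and $\|\partial^\alpha f\|_2\le Z_1$ otherwise. The Young inequality now gives the claim.

In the case \eqref{nl}, $\|f\cdot\nh u\|_{H^2}\le C\|u\|_{H^2}Z$. After $w\partial_z\partial^\alpha u\cdot\partial^\alpha u$ is integrated by parts, the vertical advection contributes at most
$$
C\sum_{|\alpha|,|\alpha'|\le2}\Big(\|\nabla w\|_{L^2_xL^\infty_z}\|\partial^{\alpha'}u\|_{L^4_xL^2_z}+\|w\|_{H^2}\|\partial_zu\|_{L^4_xL^\infty_z}\Big)\|\partial^\alpha u\|_{L^4_xL^2_z}.
$$
By \eqref{GN} this is at most $C\|u\|_{H^2}Z^2$. Both contributions are absorbed when $\|u\|_{H^2}$ is small.
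\end{proof}

\begin{proposition}\label{mode}
For small $\tau$, system \eqref{lin} with $V=V^\infty$ and $F=0$ has a solution $u^*$, in the class \eqref{H2} away from $t=0$, such that
\begin{equation}\label{size}
\|w^*\|_{E_\nu}\le C,\qquad\|u^*\|_2\le Ct^{\nu-N},\qquad\|u^*\|_{H^2}\le Ct^{\nu-2N},
\end{equation}
and $w^*\notin E_{\nu+1/2}$ on any interval $(0,\tau')$.
\end{proposition}

\begin{proof}
For finite $n$ we replace the layers $k\ge n$ by a force. With $\phi$ from Lemma \ref{model}, let
$$
g_n=\beta\sum_{k\ge n}e_k\int_0^h\chi_k^2B_k\phi\,dz,\qquad F^n=\big(-\chi_n^2(|z|)\,g_n,\,0\big).
$$
We have $\|B_k\phi\|_{2,M}\le C\lambda_k^2e^{-\lambda_k^2t}t^{\nu+1/2}$, $\|B_k\phi\|_{H^2(M)}\le C\lambda_k^4e^{-\lambda_k^2t}t^{\nu-1/2}$ and $\|\chi_n^2\|_{H^2}\le C\lambda_n^{5/2}$. Hence
$$
\int_0^h\|F^n\|_{2,M}\,dz\le Ct^{\nu-1/2},\qquad\|F^n\|_{H^2}\le C\lambda_n^{-1}t^{\nu-5}.
$$
Since $\cG\nh\cdot g_n=\phi_n$, we have $R_{F^n}=\phi_n\int_0^z\chi_n^2$. Let $\phi^n$ equal $\phi$ for $z\ge z_n$, and $R_{F^n}$ for $z<z_n$. Then $\phi^n=\cA_n\phi^n+R_{F^n}$ and $\|\phi^n\|_{E_\nu}\le C$.

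The field $V^n$ is smooth up to $t=0$. So the Galerkin method gives a solution $u^n$ of \eqref{lin} in the class \eqref{H2}, with force $F^n$ and $u^n(0)=0$. Testing with $(1-\Delta_H)u^n$ shows that $\|\nh u^n\|_2\le C_nt^\nu$, and so $w^n\in E_\nu$. Let $W^n=\cA_nw^n+R_{F^n}$. By Proposition \ref{red} with $c=\nu$ and Lemma \ref{model}(i), $W^n-\phi^n\in E_{\nu+1/2}$ and
$$
\|W^n-\phi^n\|_{E_{\nu+1/2}}\le C(\|W^n\|_{E_\nu}+1)\le C+C\sqrt\tau\,\|W^n-\phi^n\|_{E_{\nu+1/2}}.
$$
For small $\tau$ the left side is therefore bounded uniformly in $n$. Propositions \ref{red} and \ref{enlin} then give \eqref{size} for $u^n$, and a bound for $\nh u^n$ in $L^2_tH^2$.

By the Aubin--Lions lemma, a subsequence converges in $C([0,\tau];H^1)$ to a solution $u^*$ with $V=V^\infty$ and $F=0$. Since $w^n\to w^*$ in $E_{\nu-1}$, we obtain in the limit $\cA_\infty w^*-\phi\in E_{\nu+1/2}$. If $w^*$ belonged to $E_{\nu+1/2}$ on some interval $(0,\tau')$, so would $\phi$, by \eqref{cA}. Lemma \ref{model}(ii) excludes this.
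\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm2}}]
We use a bootstrap argument of the type of \cite{GS}. Let $V=V^\infty$, $v_0=V(0)$, $\sigma\in[0,1]$ and $0<t_0<\tau$. By Proposition \ref{CLT}, system \eqref{PE} has a solution $(V,0)+u$ on $[t_0,\infty)$ with $u(t_0)=\sigma u^*(t_0)$. Let $[t_0,t_1]\subset[t_0,\tau]$ be the maximal interval on which
\begin{equation}\label{boot}
\|u\|_{H^2}\le t^{\nu-2N-1}.
\end{equation}
There, the force \eqref{nl} satisfies $\|F\|_2\le C\|u\|_{H^2}^2\le Ct^\nu$, because $\nu\ge4N+2$.

Extend $u-\sigma u^*$ and $F$ by zero to $t<t_0$, and apply Proposition \ref{red} to them on $(0,t_1)$, with $c=\nu+\frac12$. By Lemma \ref{model}(i), the corresponding $W$ satisfies $\|W\|_{E_c}\le C+C\sqrt\tau\|W\|_{E_c}$. Hence, for small $\tau$,
\begin{equation}\label{sep}
\sup_z\|w-\sigma w^*\|_{2,M}\le Ct^{\nu+1/2}\qquad\text{on }[t_0,t_1].
\end{equation}
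In particular $\|w\|_2\le Ct^\nu$. Proposition \ref{enlin} and \eqref{size} now give $\|u\|_2\le Ct^{\nu-N}$, and then $\|u\|_{H^2}\le Ct^{\nu-2N}$. For $\tau$ small, independently of $t_0$ and $\sigma$, this improves \eqref{boot}. Thus $t_1=\tau$.

Let $t_0\to0$. By the Aubin--Lions lemma, a subsequence converges to a solution $U^\sigma=(V,0)+u^\sigma$ on $(0,\tau]$. It lies in the class \eqref{H2} away from $t=0$, and satisfies \eqref{boot} and \eqref{sep}. We continue it beyond $\tau$ by Proposition \ref{CLT}. Since $H^2\subset C^{1/2}$, we have $U^\sigma\in C([0,\infty);C^s)$ and $U^\sigma(0)=(v_0,0)$. By \eqref{V} and \eqref{boot}, $U^\sigma$ is a global weak solution.

If $U^\sigma=U^{\sigma'}$, then \eqref{sep} gives $(\sigma-\sigma')w^*\in E_{\nu+1/2}$. By Proposition \ref{mode}, $\sigma=\sigma'$.
\end{proof}

\section{Appendix: amplification across the layers}

\begin{proof}[Proof of Lemma \ref{amp}]
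To have an exact scaling symmetry we allow all frequencies. Let $\cY$ be the Banach space of formal sums $\sum_{\xi\in\mathbb R^2}\hat\phi(t,\xi)e^{i\xi\cdot x}$ with continuous coefficients and $\tn\phi<\infty$. The bounds \eqref{A} hold on $\cY$ for all $k\in\mathbb Z$, with the $\ell^2$ norm of the coefficients in place of $\|\cdot\|_{2,M}$. The invertible isometry $\mathcal R\phi(t,x)=\phi(9t,3x_2,3x_1)$ satisfies $\mathcal RA_k=A_{k+1}\mathcal R$. Hence
$$
P_n(\beta)=\|S_k\cdots S_{k+n-1}\|_{\cY\to\cY}
$$
is independent of $k$ and submultiplicative in $n$. Put $\varrho(\beta)=\lim P_n^{1/n}=\inf P_n^{1/n}$. Iterating \eqref{A} gives $\|A_k^l\|\le C^l/l!$, so that
\begin{equation}\label{order}
P_n(\beta)\le e^{Cn\sqrt{|\beta|}},\qquad\beta\in\mathbb C.
\end{equation}

\textbf{Step 1: one Taylor coefficient.} Let $\xi_k=3\sum_{i<k}\lambda_in_i$, summed over all integers $i<k$. Let $F_n(\beta)$ be the coefficient of $e^{i\xi_0\cdot x}$ in $S_0\cdots S_{n-1}e^{i\xi_n\cdot x}$ at time $\lambda_0^{-2}$. It is entire, and $|F_n|\le P_n$. We claim that its $n$-th Taylor coefficient is at least $c_1^n$, for some $c_1>0$.

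This coefficient comes from products of $n$ operators $A_k$, $0\le k<n$. Each factor shifts the frequency by $-d\lambda_kn_k$ with $d\in\{\pm1,\pm3\}$. For a contributing sequence of shifts, let $d_k$ be the sum of the $d$'s at level $k$. Then
$$
\sum|d_k|\le3n,\qquad\sum(d_k-3)3^kn_k=0.
$$
Treating even and odd $k$ separately, we get $d_k=3+9q_k-q_{k-2}$ with integers $q_k$ and $q_{-1}=q_{-2}=0$. Since $|3+9q|\ge3+3|q|$ for $q\in\mathbb Z$, it follows that $\sum|d_k|\ge3n+2\sum|q_k|$. So all $d_k=3$. Each level therefore occurs exactly once, and takes the frequency $\xi_{k+1}$ to $\xi_k$.

The Taylor coefficient thus equals $(Q_0\cdots Q_{n-1}1)(\lambda_0^{-2})$, where, by the definition of $A_k$,
\begin{align*}
Q_k\varphi(t)=\frac{\lambda_k^2(\xi_k\cdot e_k)^2}4\int_0^t\!\!\int_0^{t'}&e^{-|\xi_k|^2(t-t')-5\lambda_k^2t'-|\xi_{k+1}|^2(t'-t'')}\\
&\times\big(e^{2\gamma_k(t'-t'')}-e^{\gamma_k(t'-t'')}\big)\varphi(t'')\,dt''dt'
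\end{align*}
and $\gamma_k=2\lambda_k\,\xi_{k+1}\cdot n_k$. The kernel is positive, because $\gamma_k>0$ and $\xi_k\cdot e_k>0$. Let $J_k=[\lambda_k^{-2},2\lambda_k^{-2}]$. As $J_{k+1}$ lies to the left of $J_k$, we have $Q_k\mathbf 1_{J_{k+1}}\ge c_1\mathbf 1_{J_k}$, and $c_1$ is independent of $k$ by scaling. The claim follows.

\textbf{Step 2: $\varrho$ is unbounded on $\mathbb R$.} Suppose that $\varrho<L$ on $\mathbb R$, with $L\ge1$, and let $R\ge4$. By continuity of each $P_n$, submultiplicativity and compactness, $P_n\le C_RL^n$ on $[-R,R]$, with $C_R\ge1$. In the upper and lower half discs of radius $R$, the semicircle has harmonic measure at most $C/\sqrt R$ as seen from points with $|\beta|=\sqrt R$. By \eqref{order} and the subharmonicity of $\log|F_n|$,
$$
|F_n(\beta)|\le C_RL^ne^{Cn}\qquad\text{for }|\beta|=\sqrt R,
$$
with $C$ independent of $R$. Cauchy's estimate and Step 1 give $(c_1\sqrt R)^n\le C_R(Le^C)^n$ for all $n$. This is false for large $R$.

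We can therefore fix a real $\beta$ with $\varrho(\beta)=9^{\nu+1/4}$ and $\nu\ge4N+2$. Then (i) holds.

\textbf{Step 3: an infinite orbit.} Let $9^\nu<r<\varrho$. For large $l$, choose $\psi_0,\dots,\psi_l\in\cY$ with $\psi_k=S_k\psi_{k+1}$, $\tn{\psi_l}=1$ and $\tn{\psi_0}\ge\varrho^l/2$. Let $k=i$ maximize $r^k\tn{\psi_k}$. Then $\varrho^l/2\le r^lP_1^{l-i}$, so $l-i\to\infty$ as $l\to\infty$. Applying $\mathcal R^{-i}$ to $\psi_i,\dots,\psi_l$ and renumbering, we get arbitrarily long nonzero orbits with $\tn{\psi_k}\le r^{-k}\tn{\psi_0}$. They satisfy
$$
\sum_k9^{2\nu k}\tn{\psi_k}^2\le C\tn{\psi_0}^2.
$$
The space $\cY$ is the $\ell^2$ sum of the spaces $e^{i\eta\cdot x}\cY_0$, $\eta\in[0,2\pi)^2$, which are invariant under $S_k$ for $k\ge0$. So some nonzero component of the orbit satisfies the same inequality. Write $A_k^\eta=e^{-i\eta\cdot x}A_ke^{i\eta\cdot x}$ and $S_k^\eta=e^{\beta A_k^\eta}$. We have found arbitrarily long finite orbits in $\cY_0$, each with its own $\eta$, such that
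\begin{equation}\label{orbit}
\psi_k=S_k^\eta\psi_{k+1},\qquad\tn{\psi_0}=1,\qquad\tn{\psi_k}\le C9^{-\nu k}.
\end{equation}

The $\xi$-gradient of the kernel of $K_k$ is bounded by an absolute constant. Hence
$$
\|A_k^\eta-A_k^{\eta'}\|\le C\lambda_k^2|\eta-\eta'|\sup_t\int_0^t\!\!\int_0^{t'}\Big(\frac1{\sqrt{t-t'}}+\frac1{\sqrt{t'-t''}}\Big)e^{-\lambda_k^2(t'+t'')}dt''dt'.
$$
The supremum equals $C\lambda_k^{-3}$, so
\begin{equation}\label{lip}
\|S_k^\eta-S_k^{\eta'}\|\le C3^{-k}|\eta-\eta'|.
\end{equation}
Moreover $A_k^\eta$, and hence $S_k^\eta-I$, is compact on $\cY_0$. Indeed, on a bounded set of inputs, the high frequencies of the outputs are uniformly small by \eqref{A}. At a fixed frequency, the outputs are uniformly Lipschitz in $t$ and tend to zero uniformly as $t\to\infty$.

Take a sequence of orbits \eqref{orbit} whose lengths tend to infinity and whose parameters $\eta$ converge. By compactness, \eqref{lip} and the identity
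$$
\psi_k=\psi_l+\sum_{k\le i<l}(S_i^\eta-I)\psi_{i+1},
$$
in which $\psi_l$ is uniformly small for large $l$, each $\psi_k$ ranges over a precompact set. A diagonal limit satisfies \eqref{orbit} for all $k\ge0$.

\textbf{Step 4: removal of $\eta$.} Define
$$
\phi_k=\psi_k+\sum_{i\ge k}S_k\cdots S_{i-1}(S_i-S_i^\eta)\psi_{i+1}.
$$
By (i), \eqref{orbit} and \eqref{lip}, the series converges and $\tn{\phi_k-\psi_k}\le C9^{-(\nu+1/2)k}$. By construction, $\phi_k=S_k\phi_{k+1}$. If all $\phi_k$ vanished, we would have $1=\tn{\psi_0}\le P_k\tn{\psi_k}\le C9^{-k/8}$ for all $k$, which is absurd. Since the $S_k$ are real, the real or the imaginary part of $(\phi_k)$ is a nonzero real orbit. All its terms are nonzero, because the $S_k$ are invertible. This proves (ii).
\end{proof}

\end{document}
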